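\documentclass[11pt,oneside,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\jr}{\langle r\rangle}
\newcommand{\bk}{\bar\kappa}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
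\newcommand{\bff}{\mathbf f}
\newcommand{\bn}{\mathbf n}

\begin{document}

\title[Filament solutions in dimension three]{Filament solutions for the supercritical Bahri--Coron problem in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}: Let $\Omega$ be a smooth bounded domain in $\R^3$ which is not simply connected. We prove that the problem
$$-\Delta u=u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega$$
is solvable for \emph{every} sufficiently large $p$. No symmetry or non-degeneracy is assumed, and no resonant exponents are excluded. The solutions concentrate along a shortest non-contractible loop of $\overline\Omega$. The basic cell is the planar Lane--Emden profile, with a small periodic modulation along the loop.

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain with smooth boundary. This paper concerns the problem
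\begin{equation}\label{P}
-\Delta u=u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
in dimension $n=3$, for exponents far above the critical one.

For $p\ge\frac{n+2}{n-2}$ the shape of the domain decides solvability. Star-shaped domains carry no solution \cite{Po}, while annuli carry one for each $p$ \cite{KW}. At the critical exponent, Bahri and Coron \cite{BC} obtained a solution whenever $\Omega$ has nontrivial reduced homology with $\Z_2$ coefficients. Rabinowitz asked whether topology also forces existence above the critical exponent, see \cite{Br}. Passaseo \cite{Pa1,Pa2} showed that it does not if $n\ge4$ and $p\ge\frac{n+1}{n-3}$. His examples, which are solid tori, have no analogue in $\R^3$, where a solid torus of revolution has solutions for all $p$ (see \cite{MP}).

Without symmetry, supercritical solutions have been found in special regimes. One is that of exponents close to the critical one: see del Pino, Felmer and Musso \cite{dfm} for positive solutions, and Musso and Wei \cite{mw} for sign-changing ones, in domains with a small hole. Another is that of domains close to a model: small round holes \cite{dpw,DW}, perturbed annuli \cite{AGG} and thin tubes \cite{PPS}. The work closest to ours is by del Pino, Musso and Pacard \cite{dmp}. For $n\ge8$ and $p$ slightly below $\frac{n+1}{n-3}$, they construct solutions which concentrate along a non-degenerate, negatively curved closed geodesic of $\partial\Omega$, provided $p$ avoids a resonant set.

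We show that in dimension three the fundamental group alone forces solvability for all large exponents.

\begin{theorem}\label{teo}
Let $\Omega\subset\R^3$ be a bounded smooth domain which is not simply connected, and let $L_0$ be the least length of a non-contractible loop in $\overline\Omega$. There exists $p_0=p_0(\Omega)$ such that Problem \eqref{P} has a solution $u_p$ for every $p\ge p_0$. As $p\to\infty$,
$$\|u_p\|_\infty\to\sqrt e,\qquad p\int_\Omega|\nabla u_p|^2\to8\pi e\,L_0 .$$
Up to subsequences, $p\,u_p^p$ converges weakly to $8\pi\sqrt e$ times the length measure of a non-contractible loop of length $L_0$.
\end{theorem}

The theorem applies whenever some component of $\partial\Omega$ has positive genus. It says nothing about the range $5<p<p_0(\Omega)$, or about simply connected domains with cavities.

Across the loop, $u_p$ resembles the planar spike of \cite{RW,EMP}, whose width is about $e^{-p/4}$. Three difficulties arise. First, a shortest loop solves an obstacle problem, so it is in general only $C^{1,1}$, and it need not be isolated. Second, the planar profile grows logarithmically, so the loop interacts with itself and with $\partial\Omega$ at all scales. We deal with both by minimizing over smoothed polygons, in the spirit of the broken geodesics of Morse theory \cite{Mi}.

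The third difficulty is resonance: eigenvalues of the linearized operator keep crossing zero. This phenomenon was analysed by Malchiodi and Montenegro \cite{MM}, and it is the reason for the gap conditions in \cite{dmp,PPS,KPV}. A gap condition would not help here, because the resonances move with the unknown loop. Instead we excite the resonant mode, as in Dancer's periodic solutions \cite{Da}. Its quartic energy has a definite sign, because the planar profile is almost degenerate under dilations. The number of oscillations is then selected together with the loop.

Section \ref{cell} describes the basic cell. In Section \ref{first} we place it along a loop and compute the energy. Section \ref{scheme} gives the scheme of the proof, which is carried out in Sections \ref{lin}--\ref{min}.

\section{About the basic cell}\label{cell}

Set $g(v)=(v/p)_+^p$, $\alpha=\frac2{p-1}$ and $\jy=(1+|y|^2)^{1/2}$. Let $V$ be the radial solution of
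$$\Delta V+g(V)=0\ \text{ in }\R^2,\qquad V(0)=p.$$
As $p\to\infty$, $V-p$ converges locally smoothly to the Liouville bubble $W=-2\log(1+|y|^2/8)$. The function $-|y|V'$ is increasing, $-|y|W'\to4$ at infinity, and $g^{(i)}(V)\le e^{(1-i/p)(V-p)}$. Hence, for large $p$ and $i,j\le8$,
$$g^{(i)}(V)\le C\jy^{-3.99},\qquad|\nabla^jg(V)|\le C\jy^{-3.99-j}.$$
It follows that $m=\frac1{2\pi}\int g(V)\to4$, and that there is a number $\ve$ with
\begin{equation}\label{eps}
V(y)=m\log\frac1{\ve|y|}+O(|y|^{-1.99})\ \text{ at infinity},\qquad m\log\frac1\ve=p+O(1).
\end{equation}
Thus $\ve$ is exponentially small. We write $A\lesssim A'$ if $A\le p^CA'$ for a constant $C$; any positive power of $\ve$ absorbs such factors. We fix the scales
$$h=\ve^{-0.001},\qquad b=\ve^{0.01},\qquad r_1=\ve^{-0.1},\qquad r_0=\ve^{-0.4}.$$

The dilations $V_\la(y)=\la^{-\alpha}V(y/\la)$ solve the same equation. Therefore $Z=\alpha V+y\cdot\nabla V$ is annihilated by $\mathcal L=-\Delta-g'(V)$. Fix a smooth compactly supported field $\mathbf Z(y)$, equal to $y$ times a radial function, and normalize it by $\int\mathbf Z\otimes\nabla V=\mathrm{Id}$. The next lemma is proved in the Appendix.

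\begin{lemma}\label{spec}
For large $p$, the operator $\mathcal L$ has exactly one negative eigenvalue $-k^2$, and $k$ has a positive limit as $p\to\infty$. The normalized eigenfunction $\psi$ is radial and decays exponentially. With $q=g''(V)\psi^2$,
\begin{equation}\label{qZ}
\int\psi Z=0,\qquad\int qZ=2k^2.
\end{equation}
Let $\ve^{-0.06}\le R\le\ve^{-1}$, and let $\phi\in H^1(B_R)$ satisfy $\int\phi\psi=0$. Put $\ba=\int\phi\mathbf Z$ and $\phi^\perp=\phi-\ba\cdot\nabla V$. Then
$$\int_{B_R}|\nabla\phi|^2-g'(V)\phi^2\ \ge\ p^{-C}\int_{B_R}\big(|\nabla\phi^\perp|^2+\jy^{-2}(\phi^\perp)^2\big)-CR^{-2}|\ba|^2 .$$
\end{lemma}

From now on, exponentially decaying profiles such as $\psi$ are cut off at $|y|=\ve^{-0.05}$. This causes errors $O(\ve^{100})$, which we do not record.

To bend the cell we write it as a superposition of point sources. Let $V(y)=\mathcal V(|y|^2)$ and define
$$\cG(x)=-\frac1\pi\int_\R\mathcal V'(|x|^2+u^2)\,du,\qquad x\in\R^3 .$$
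Then $\cG$ is smooth, and $\nabla^j\big(\cG-\frac m{2|x|}\big)=O(|x|^{-2.99-j})$ at infinity for $j\le6$. Integration in polar coordinates gives $\int_\R\nabla_y\cG(y,u)\,du=\nabla V(y)$. For $\la=e^\xi$, put $\mu=\la^{-\alpha}$ and $U(\xi,|x|^2)=\mu\la^{-1}\cG(x/\la)$. Comparing with \eqref{eps} for large $|y|$, we get
\begin{equation}\label{abel}
\int_{-T}^TU(\xi,|y|^2+u^2)\,du=V_\la(y)+m\mu\log\frac{2\ve T}\la+o(1)\qquad\text{as }T\to\infty .
\end{equation}

\section{First approximation and expansion of the energy}\label{first}

\subsection*{The loops}
Let $d$ be a smooth function which is positive in $\Omega$ and equals the signed distance to $\partial\Omega$ near $\partial\Omega$. Put $\bn=\nabla d$. Consider the shortest non-contractible loops of $\overline\Omega$, parametrized on $\R/\Z$ with constant speed. They are bounded in $C^{1,1}$ \cite{MS,ABB}. They are embedded, since a double point would split off a shorter non-contractible loop. So they form a compact subset of $C^1$, and they satisfy a uniform chord-arc condition.

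Let $K=\lfloor1/(\ve h)\rfloor$. For $X=(X_j)_{j\in\Z/K\Z}$ with $X_j\in\R^3$, we set
$$\|X\|^2=\frac1K\sum|X_j|^2,\quad DX_j=K(X_{j+1}-X_j),\quad\Delta X_j=K(DX_j-DX_{j-1}),\quad\ell_j=|DX_j|.$$
Let $\chi$ be the convolution of $1_{[-1/2,1/2]}$ with an even smooth probability density supported in $[-0.1,0.1]$. Let $\Theta(t)=(1-|t|)_+$ and $\varphi=\chi*\Theta$. Put $\chi_j(t)=\chi(Kt-j)$ and $\varphi_j(t)=\varphi(Kt-j)$. To $X$ we associate the smooth loop
$$\Gamma=\sum X_j\varphi_j,\qquad\text{for which}\qquad\Gamma''=\sum\Delta X_j\,\chi_j .$$
We have $\hat\Theta\ge0$, and $\hat\chi,\hat\Theta\ge c$ on $[-\pi,\pi]$. Hence the $L^2$ norms of $\sum X_j\chi_j$ and $\sum X_j\varphi_j$ are comparable to $\|X\|$, and
\begin{equation}\label{riesz}
\int_0^1\Big(\sum X_j\chi_j\Big)\cdot\Big(\sum X_j\varphi_j\Big)dt\ge c\|X\|^2 .
\end{equation}

Let $d_0=c_0/p$. Define $\cB$ as the compact set of those $X$ for which $\Gamma$ is a non-contractible loop in $\Omega$ and
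$$\|DX\|^2\le L_0^2+\delta,\qquad\|\Delta X\|\le B,\qquad\min_jd(X_j)\ge d_0 .$$
The constants $c_0$ (small), $B$ (large) and $\delta$ (small) are fixed in this order in Section \ref{min}, independently of $p$. Before that section, constants may depend on them.

Sampling a shortest loop and pushing it inwards by $3d_0\bn$, we find $X^0\in\cB$ with $\|DX^0\|\to L_0$. The loops of $\cB$ are bounded in $H^2$. By compactness, each of them is $o_\delta(1)$-close in $C^1$ to a shortest loop, and $\max|\ell_j-L_0|=o_\delta(1)$. Here $o_\delta(1)\to0$ as $\delta\to0$ and $p\to\infty$. In particular, the chord-arc constant does not depend on $B$.

Let $u_j=DX_j/\ell_j$ and $T_j=(u_j+u_{j-1})/(1+u_j\cdot u_{j-1})$. On the support of $\varphi_j$, the vector $T_j$ is within $CK^{-1/2}$ of the unit tangent. Given vectors $n_j$, the variation
\begin{equation}\label{corr}
\dot X_j=n_j+\theta_jT_j
\end{equation}
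has $\dot\ell_j=u_j\cdot Dn_j+D\theta_j$. We always choose $\theta$, of mean zero, so that $\dot\ell_j$ does not depend on $j$. Summation by parts gives $\|\theta\|\le C\|n\|$, and clearly $\|D\theta\|\le C\|Dn\|$.

\subsection*{The approximate solution}
We work in the expanded domain $\Omega_\ve=\Omega/\ve$. If $v\ne0$ solves
\begin{equation}\label{eqex}
\Delta v+g(v)=0\ \text{ in }\Omega_\ve,\qquad v=0\ \text{ on }\partial\Omega_\ve,
\end{equation}
then $v>0$, and $u(x)=p^{-1}(p\ve^2)^{-1/(p-1)}v(x/\ve)$ solves \eqref{P}. The energy of \eqref{eqex} is
$$J(v)=\int_{\Omega_\ve}\frac12|\nabla v|^2-\frac p{p+1}(v/p)_+^{p+1}.$$

Let $\gamma(s)$ be the arclength parametrization of $\Gamma/\ve$. Denote its length by $l\simeq1/\ve$ and its curvature by $\kappa=\gamma''$. Let $\bk$ be $\ve$ plus the maximal function of $\kappa$. Then
$$\|\bk\|_2+\|\bk\|_\infty+h\|\kappa'\|_2+h\|\kappa'\|_\infty\le C\ve^{1/2}.$$
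The letter $\omega$ stands for any function $\omega(s)\ge0$ with $\|\omega\|_1+\|\omega\|_\infty\lesssim\ve^{0.98}$, for instance $\bk^2$.

Let $r=\operatorname{dist}(x,\gamma)$. In the \emph{tube} $\{r<r_0\}$ we write $x=\gamma(s)+y$ with $y\perp\gamma'(s)$. In a parallel frame the metric is $(1-\kappa\cdot y)^2ds^2+dy^2$. The words even, odd and radial refer to $y$, and $\perp$ on a vector denotes its normal part.

For $|u|\le l/2$ put $\gamma_u=\gamma(s+u)-\gamma(s)$. The tangent oscillates by at most $C\min\{|u|\bk,(\ve|u|)^{1/2}\}$ between $s$ and $s+u$. Therefore
\begin{equation}\label{geo}
\begin{gathered}
|\gamma_u^\perp|\le Cu^2\bk,\qquad\big||\gamma_u|^2-u^2\big|\le C\min\{u^4\bk^2,\ve|u|^3\},\\
|\gamma_u\cdot\gamma'(s)-u|\le Cu^2\bk\,(\ve|u|)^{1/2}.
\end{gathered}
\end{equation}
Moreover $|y-\gamma_u|\simeq|y|+|u|$ for normal $y$ with $|y|\le d_0/\ve$.

The Newtonian potential of $\jr^{-2}1_{\Omega_\ve}$ is at most $Cp^2$. This follows from $\jr^{-2}\le C\int\langle x-\gamma(s)\rangle^{-3}ds$. Using that potential as a supersolution, we obtain the Hardy inequality
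\begin{equation}\label{hardy}
\|\jr^{-1}\phi\|_2\lesssim\|\nabla\phi\|_2,\qquad\phi\in H^1_0(\Omega_\ve).
\end{equation}
We shall use the norms
$$\|\phi\|_*=\|\nabla\phi\|_2+\|\Delta\phi\|_2,\qquad\|S\|_{**}=\|\jr S\|_2 .$$
Sobolev's inequality and local elliptic estimates give $\|\phi\|_\infty\le C\|\phi\|_*$.

Write the Green function of $\Omega_\ve$ as $\frac1{4\pi|x-x'|}-H(x,x')$. For $j=0,1$ we have the standard bound
\begin{equation}\label{H}
|\nabla_x^jH(x,x')|\le C\big(\operatorname{dist}(x,\partial\Omega_\ve)+|x-x'|\big)^{-1-j}.
\end{equation}
Near $\gamma$, all derivatives of $H$ of order $j$ are $\lesssim\ve^{1+j}$. Put $\Lambda=-\log(\ve h)$ and
$$\cK f(s)=\int_{|u|<l/2}\Big[\frac1{2(|\gamma_u|^2+h^2)^{1/2}}-2\pi H(\gamma(s),\gamma(s+u))\Big]f(s+u)\,du .$$
The next lemma determines the width $\la(s)=e^{\xi(s)}$ of the cell. Recall that $\mu=e^{-\alpha\xi}$.

\begin{lemma}\label{width}
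The equation $\cK\mu=(\Lambda+\xi)\mu$ has a solution $\xi$, depending smoothly on $X$, with
$$\|\xi\|_\infty\le C\log p,\qquad\|\xi'\|_\infty+\|\xi''\|_1+\|\xi''\|_\infty\lesssim\ve .$$
\end{lemma}

\begin{proof}
By \eqref{geo} and \eqref{H}, $\cK1=\Lambda+O(\log p)$, and $\cK$ has norm at most $\Lambda+C\log p$ on every $L^i$, $1\le i\le\infty$. Since $\alpha\Lambda\to0.4995<\frac12$, the operator $1-\alpha\Lambda+\alpha\cK$ has a bounded inverse on these spaces. The equation reads
$$(1-\alpha\Lambda+\alpha\cK)\xi=\cK1-\Lambda+O(\alpha\|\xi\|_\infty^2),$$
and we solve it by contraction.

Now differentiate it in $s$ at fixed $u$. Since $|\gamma'|=1$,
$$\big|\partial_s|\gamma_u|^2\big|\le C\ve u^2,\qquad\big|\partial_s^2|\gamma_u|^2\big|\le Cu^2\big(\bk(s)^2+\bk(s+u)^2\big).$$
So the first two derivatives of the kernel are $\lesssim\ve\langle u\rangle^{-1}$ and $\lesssim(\bk(s)^2+\bk(s+u)^2)\langle u\rangle^{-1}$. The same inverse gives the bounds for $\xi'$ and $\xi''$.
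\end{proof}

In particular $\la^{\pm1}\lesssim1$ and $\mu=1+O(p^{-1}\log p)$. We define $v_X\in H^1_0(\Omega_\ve)$ by
$$-\Delta v_X=\varrho:=-\Delta\int U(\xi(s),|x-\gamma(s)|^2)\,ds .$$
Up to a harmonic function of size $\lesssim\ve^{1.99}$,
\begin{equation}\label{vX}
v_X(x)=\int\big[U(\xi(s),|x-\gamma(s)|^2)-2\pi m\,\mu(s)H(x,\gamma(s))\big]ds .
\end{equation}
The error is $\cR=\varrho-g(v_X)$. We write $V_\la$ for $V_{\la(s)}(y)$, and we introduce the force
$$\bff=\frac m2\,\cS\gamma+\bb,\qquad\cS\gamma=\int_{1<|u|<l/2}\frac{\gamma_u}{|u|^3}\,du,\qquad\bb=-2\pi m\int\mu(s')\nabla_xH(\gamma(s),\gamma(s'))\,ds'.$$
By \eqref{geo} and \eqref{H},
\begin{equation}\label{fb}
|\cS\gamma|\le Cp\,\bk,\qquad|\gamma'\cdot\cS\gamma|\le C\bk,\qquad|\bb|\le C\ve/d(\Gamma).
\end{equation}

\begin{lemma}\label{error}
{\rm(i)} In the tube, the even part of $v_X-V_\la$ is $\lesssim\jy^2\omega$, and its odd part is
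$$y\cdot\bff+O\big(|y|\,\bk\log(p+|y|)\big).$$
In the whole of $\Omega_\ve$, we have $g^{(i)}(v_X+t)\lesssim\jr^{-3.99}$ for $|t|\le1$ and $i\le8$.

{\rm(ii)} In the tube, the even part of $\cR$ is $\lesssim\jy^{-1.99}\omega$, and its odd part is $\lesssim\jy^{-2.99}\bk$. Moreover
\begin{gather}
\|\cR\|_{**}\lesssim\ve^{1/2},\qquad\|\cR1_{\{r>r_1\}}\|_{**}\lesssim\ve^{0.59},\label{Rnorm}\\
\int_{|y|<r_1}\cR\,\nabla_yV_\la\,dy=2\pi m\,\bff^\perp+O(\bk\log p).\label{moment}
\end{gather}
\end{lemma}

\begin{proof}
At $x=\gamma(s)+y$, the first integrand in \eqref{vX} is
$$U\big(\xi(s+u),\,|y|^2+|\gamma_u|^2-2y\cdot\gamma_u\big).$$
We compare it with $U(\xi(s),|y|^2+u^2)$, and set $R=\jy+|u|$.

\emph{Even part.} In the Taylor expansion of the difference, the term containing $u\xi'(s)$ is odd in $u$ and integrates to zero. The term containing $y\cdot\gamma_u$ is odd in $y$. By \eqref{geo}, the $y$-derivatives of order $j\le2$ of the remainder are $\lesssim R^{1-j}\,\Xi$. Here $\Xi$ is $\bk^2$ plus the mean of $|\xi''|$ between $s$ and $s+u$. Integrating in $u$, we see that the Hessian of the even part of $v_X-V_\la$ is $\lesssim\omega$.

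At $y=0$, write $v_X$ as $m\cK\mu$ plus the integral of $U-\frac m2\mu(|\gamma_u|^2+h^2)^{-1/2}$. This last kernel is $\lesssim h^2R^{-2.99}$. The same expansion and \eqref{abel} show that its integral is $\mu(p-m\Lambda-m\xi)+O(\omega)$. By Lemma \ref{width}, $v_X(\gamma(s))=p\mu+O(\omega)=V_\la(0)+O(\omega)$.

\emph{Odd part.} By the mean value theorem, the odd part of the integrand is $-2y\cdot\gamma_u$ times a value of $\partial_2U$, the derivative of $U$ in its second argument. The range $|u|\le|y|+p^C$ contributes $O(|y|\bk\log p)$. Beyond this range,
$$\partial_2U=-\frac m{4|u|^3}\Big(1+O\Big(\frac{\log p}p+\ve|u|+\frac{|y|+p^C}{|u|}\Big)\Big).$$
Integrating, and adding the term with $H$, we get the stated formula.

\emph{Global bounds.} Let $\gamma(s)$ be a point of the loop nearest to $x$. The gradients of the two kernels differ by $\lesssim R^{-2}(\ve R)^{1/2}$. Hence, for $r\le d_0/(4\ve)$,
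\begin{equation}\label{glob}
|\nabla v_X-\nabla_yV_\la|\lesssim(\ve/\jr)^{1/2},\qquad|v_X-V_\la|+\jr^{3.99}|\varrho-g(V_\la)|\lesssim(\ve\jr)^{1/2}.
\end{equation}
Where $\ve r\ge p^{-C}$ we have $|v_X|\le C'\log p$, so that $g^{(i)}(v_X+t)\le\ve^{100}$ there. This completes (i). It also gives $|\cR|\lesssim\jr^{-3.99}(\ve\jr)^{1/2}$ everywhere, so the region $r>r_0$ contributes $\lesssim r_0^{-1.49}\le\ve^{0.59}$ to $\|\cR\|_{**}$.

\emph{The error in the tube.} The kernel of $\varrho$ is of order $R^{-4.99}$. As above, the even part of $\varrho-g(V_\la)$ is $\lesssim\jy^{-1.99}\omega$, and its odd part is $O(|y|\bk\la^{-2}\langle y/\la\rangle^{-3.99})$. We combine this with (i) and expand $g(v_X)$ around $V_\la$. This gives the pointwise bounds in (ii), and then \eqref{Rnorm}. Finally, \eqref{moment} follows from
$$\int g'(V_\la)(y\cdot\bff)\nabla_yV_\la\,dy=-2\pi m\mu\,\bff^\perp.\qedhere$$
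\end{proof}

The natural variable along the filament is $\tau$, defined by $d\tau=ds/\la$. We put
$$\cT=\int\frac{ds}\la,\qquad\Phi(X)=k\cT,\qquad E(X)=J(v_X).$$

\begin{lemma}\label{energy}
We have $E=4\pi p\,l\,(1+o(1))$. Let a dot denote the derivative along a variation $\dot X$, and put $Y=\ve^{-1}\sum\dot X_j\varphi_j$, regarded as a function of $s$. Then
\begin{gather}
\dot E=-2\pi m\int\bff^\perp\cdot Y\,ds+O(\ve^{1/2}\log p)\|Y\|_2,\qquad|\dot\Phi|\lesssim\ve^{-1/2}h^{-1}\|Y\|_2,\label{Edot}\\
\Big\|\sup_{|y|<r_0}|\dot v_X+Y\cdot\nabla_yV_\la|\Big\|_{L^2(ds)}\lesssim h^{-1}\|Y\|_2 .\label{vdot}
\end{gather}
\end{lemma}

\begin{proof}
The density $\varrho$ has mass $8\pi+o(1)$ per unit length, and $v_X=p(1+o(1))$ where this mass concentrates. The potential term of $J$ is $O(l)$. This gives the first claim.

We have $\|Y'\|_2\le Ch^{-1}\|Y\|_2$. Differentiating the equation of Lemma \ref{width} gives $\|\dot\xi\|_2\lesssim\|Y'\|_2+\ve\|Y\|_2$, and the bound for $\dot\Phi$ follows.

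Now differentiate \eqref{vX}, and replace $Y(s+u)$ by $Y(s)$ in the term containing $\nabla U$. This yields $-Y(s)\cdot\nabla v_X$, with errors controlled by the maximal functions of $Y'$, $\dot\xi$ and $\ve Y$. Together with \eqref{glob}, this proves \eqref{vdot}. Similarly $\|\nabla\dot v_X\|_2\lesssim\|\dot\varrho\|_{**}\lesssim\|Y\|_2$.

Finally, $\dot E=\int\cR\,\dot v_X$. On $\{r<r_1\}$ we use \eqref{vdot} and \eqref{moment}. On $\{r>r_1\}$ we use \eqref{Rnorm} and \eqref{hardy}.
\end{proof}

\section{Scheme of the proof}\label{scheme}

Let $L=-\Delta-g'(v_X)$, and let $Q$ be its quadratic form on $H^1_0(\Omega_\ve)$. Put $\Psi=\la^{-1/2}\psi(y/\la)$. The components of a function $\phi$ along the unstable mode and along the translations are
$$w_\phi(s)=\frac1\la\int\phi\,\Psi\,dy,\qquad\ba_\phi(s)=\frac1{\mu\la}\int\phi\,\mathbf Z(y/\la)\,dy .$$
To fix the position of the filament we impose the $2K$ conditions
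\begin{equation}\label{ort}
\int_0^1\chi_j\,\ba_\phi\cdot\bc_j\,dt=0\qquad\text{for all $j$ and all }\bc_j\perp T_j .
\end{equation}
Let $\cX$ be the space of all $\phi\in H^1_0(\Omega_\ve)$ which satisfy \eqref{ort} and $w_\phi\equiv0$.

On functions $w(\tau)\Psi$, the operator $L$ acts essentially as $\mathcal D=-\partial_\tau^2-k^2$. So resonance occurs when $\Phi\in2\pi\Z$. Fix a constant $C_2$. For an integer $N$, define
$$\sigma=2\pi N-\Phi(X),\qquad\cB_N=\{X\in\cB:\ 1\le\sigma\le p^{C_2}\},\qquad N_1=\lfloor bN\rfloor .$$
The \emph{band} consists of the modes $e^{2\pi in\tau/\cT}$ with $\big||n|-N\big|\le N_1$. Let $\cH$ be the space of all $\phi\in H_0^1(\Omega_\ve)$ which satisfy \eqref{ort} and for which $w_\phi$ has no mode in the band.

We write $\phi=L^{-1}S$ if $\phi\in\cH$ and $Q(\phi,\cdot)=\langle S,\cdot\rangle$ on $\cH$. We define $L_\cX^{-1}$ in the same way, using $\cX$. In Section \ref{lin} we prove the following.

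\begin{proposition}\label{linprop}
{\rm(a)} For $X\in\cB$, the form $Q$ is positive definite on $\cX$. The function $F=E-\frac12\langle\cR,L_\cX^{-1}\cR\rangle$ satisfies
$$0\le E-F\le C\ve h^2\log^2p .$$
{\rm(b)} For $X\in\cB_N$, the operator $L^{-1}$ exists and $\|L^{-1}S\|_*\lesssim b^{-1}\|S\|_{**}$.
\end{proposition}

Let $A(z)=\sum_{|n|\le N_1}A_ne^{2\pi inz}$ be a complex function on $\R/\Z$. With $k_N=2\pi N/\cT$, we look for a solution of the form
$$v=v_X+w\Psi+\zeta,\qquad w=\cT^{-1/2}\operatorname{Re}\big(A(\tau/\cT)e^{ik_N\tau}\big),\qquad\zeta\in\cH .$$
The next two propositions are proved in Section \ref{nonlinsec}.

\begin{proposition}\label{nonlin}
Let $X\in\cB_N$ and $\|A\|_4\lesssim1$. There is a unique $\zeta\in\cH$ with $\|\zeta\|_*\le\ve^{0.48}$ such that $J'(v)$ vanishes on $\cH$. It depends smoothly on $(X,A)$. The function $\cF(X,A)=J(v)$ has the expansion
\begin{equation}\label{expa}
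\cF=F(X)+\frac k{2\cT}\Big[\sum\sigma_n|A_n|^2-\frac12\langle\cM|A|^2,|A|^2\rangle+\mathsf r(A)\Big].
\end{equation}
Here $\sigma_n=(\sigma+2\pi n)(1+O(b))$, and $\mathsf r$ is $O(\ve^{0.005})$ in $C^2$ for the $L^4$ norm. The operator $\cM$ is real and symmetric on $L^2(\R/\Z)$, and depends continuously on $X$. There is a constant $C$, independent of $C_2$, with
\begin{equation}\label{twist}
\|\cM\|\le p^C,\qquad\langle\cM1,1\rangle\ge p^{-C}.
\end{equation}
\end{proposition}

\begin{proposition}\label{res}
There is a $C^1$ map $A(X,\vartheta)$ on $\cB_N\times S^1$, with $\|A\|_4\lesssim1$, such that $I(X,\vartheta)=\cF(X,A(X,\vartheta))$ satisfies
$$I=F(X)+\mathfrak c(X)\sigma^2+O(\ve^{1.001}),\qquad\ve p^{-C_1}\le\mathfrak c\le\ve p^{C_1}.$$
The constant $C_1$ does not depend on $C_2$. If $\partial_\vartheta I=0$, then $\partial_A\cF=0$.
\end{proposition}

The energy is essentially insensitive to the parametrization of the loop, so we add a term which penalizes uneven sides. Let $\bar\ell$ be the mean of the $\ell_j$. For a large constant $C_*$, put
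$$\Pi(X)=C_*\,p\,\ve^{-1}\|\ell-\bar\ell\|^2 .$$

\begin{lemma}\label{crit}
If $(X,\vartheta)$ is an interior critical point of $I+\Pi$, then $v$ solves \eqref{eqex}.
\end{lemma}

\begin{proof}
By Proposition \ref{res}, $\partial_A\cF=0$. So $J'(v)$ vanishes on $\cH$ and on every $w\Psi$ with $w$ in the band. Hence
$$J'(v)\phi=\int_0^1\Big(\sum\bc_j\chi_j\Big)\cdot\ba_\phi\,dt\qquad\text{for some }\bc_j\perp T_j .$$
Take the variation \eqref{corr} with $n_j=\ve\bc_j$. It leaves $\Pi$ unchanged, so $J'(v)\dot v=0$, where $A$ is kept fixed. Also $Y^\perp=\sum\bc_j\varphi_j+o(\|\bc\|)$ in $L^2(dt)$.

By \eqref{vdot}, $\ba_{\dot v_X}=-Y^\perp+o(\|\bc\|)$. The function $\phi=v-v_X$ satisfies \eqref{ort} for every $X$. Differentiating this identity gives
$$|J'(v)\dot\phi|\lesssim\|\phi\|_\infty\|\bc\|^2\lesssim\ve^{1/4}\|\bc\|^2 .$$
Now \eqref{riesz} yields $0=J'(v)\dot v\le-c\|\bc\|^2$. Thus $\bc=0$.
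\end{proof}

In Section \ref{min} we choose $N$ so that $I+\Pi$ has an interior minimum.

\section{The linear problem: proof of Proposition \ref{linprop}}\label{lin}

\begin{proof}[Proof of Proposition \ref{linprop}]
\emph{Step 1: coercivity.} Let $\phi\in\cX$, and write $\ba=\ba_\phi$ and $\phi^\perp=\phi-\ba\cdot\nabla_yV_\la$. The vector $\ba$ is normal to $\gamma$. So \eqref{ort} and the Poincar\'e inequality on intervals of length $O(h)$ give
$$\|\ba\|_2\le Ch\|\ba'\|_2\le Ch\|\partial_s\phi\|_{L^2(r<r_1)}+\ve^{0.4}\|\nabla\phi\|_2 .$$
On $\{r<r_1\}$ we replace the metric by the product metric, and $g'(v_X)$ by $g'(V_\la)$. On $\{r>r_1\}$ we drop the potential. By Lemma \ref{error} and \eqref{hardy}, this changes $Q(\phi)$ by at most $\ve^{0.19}\|\nabla\phi\|_2^2$.

Apply Lemma \ref{spec} on each slice. The resulting negative term is $\lesssim r_1^{-2}\|\ba\|_2^2$. Since $h^2\ll\ve^{-0.19}$, all errors can be absorbed, and we obtain
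\begin{equation}\label{coer}
Q(\phi)\ge\frac34\int_{r>r_1}|\nabla\phi|^2+\frac12\int_{r<r_1}|\partial_s\phi|^2+p^{-C}\int_{r<r_1}\big(|\nabla_y\phi^\perp|^2+\jy^{-2}(\phi^\perp)^2\big).
\end{equation}
Consequently
\begin{equation}\label{coer2}
\|\ba\|_2\le Ch\,Q(\phi)^{1/2},\qquad\|\nabla\phi\|_2\lesssim h\,Q(\phi)^{1/2}.
\end{equation}

\emph{Step 2: the bound for $E-F$.} By \eqref{Rnorm}, \eqref{moment}, \eqref{coer} and \eqref{coer2},
$$\langle\cR,\phi\rangle=2\pi m\int\bff\cdot\ba\,ds+O(\ve^{1/2}h\log p)\,Q(\phi)^{1/2}.$$
Split the integral defining $\cS\gamma$ at $|u|=h$. The inner part equals $2\cdot\frac12(\log h)\kappa=(\log h)\kappa$, up to $O(h\|\kappa'\|_2)=O(\ve^{1/2})$ in $L^2$. The outer part and $\bb$ have derivatives $O(\ve^{1/2}/h)$ in $L^2$.

Recall that $\Gamma''=\sum\Delta X_j\chi_j$ and $\sum\chi_j=1$. It follows that $\bff^\perp|\Gamma'|$ lies within $C\ve^{1/2}$, in $L^2(ds)$, of a function $\sum\bc_j\chi_j$ with $\bc_j\perp T_j$. By \eqref{ort}, $|\int\bff\cdot\ba\,ds|\le C\ve^{1/2}\|\ba\|_2$. Thus
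$$|\langle\cR,\phi\rangle|\le C\ve^{1/2}h\log p\;Q(\phi)^{1/2},$$
which proves (a).

\emph{Step 3: the inverse on $\cH$.} A computation in the tube, using Lemmas \ref{width} and \ref{error}, gives for all $w$ and $\phi$
\begin{equation}\label{block}
\Big|Q(w\Psi,\phi)-\int(\mathcal Dw)\,w_\phi\,d\tau\Big|\lesssim\ve^{1/2}\|w\|_{H^1}\|\nabla\phi\|_2 .
\end{equation}
The space $\cH$ is the direct sum of $\cX$ and the functions $w\Psi$ with $w$ off the band. Off the band, $\mathcal D^{-1}:H^{-1}\to H^1$ has norm at most $C/b$.

By \eqref{coer2} and \eqref{block}, $L$ is therefore invertible on $\cH$, with norm $\lesssim b^{-1}$ from $H^{-1}$ to $H_0^1$. In the same norm,
\begin{equation}\label{diag}
L^{-1}=\mathcal D^{-1}\oplus L_\cX^{-1}+O(\ve^{0.47}).
\end{equation}
Finally, $\phi=L^{-1}S$ solves $L\phi=S+\mathfrak m$, where $\mathfrak m$ is a combination of the functions that define the constraints. These are supported in $r\lesssim\ve^{-0.05}$ and have bounded frequency in $\tau$, and $\|\nabla\mathfrak m\|_2\lesssim\|\mathfrak m\|_2$. Testing the equation with $\mathfrak m$ bounds $\|\mathfrak m\|_2$, and hence $\|\Delta\phi\|_2$.
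\end{proof}

The square of the unstable mode produces radial sources of the form
$$S[f]=f(\tau)\,\la^{\alpha-3}q(y/\la)=f\,g''(V_\la)\Psi^2 .$$
We need to know that they hardly interact with $\cR$, and that they produce a large response.

\begin{lemma}\label{radial}
Let $f$ have no frequencies of modulus between $k/2$ and $3k/2$, and write $S=S[f]$. Then
\begin{gather}
\|\nabla L^{-1}S\|_2\lesssim h^2\|f\|_2,\qquad|\langle S,L^{-1}S\rangle|\lesssim\|f\|_2^2,\label{rad1}\\
|\langle\cR,L^{-1}S\rangle|\lesssim\ve^{0.54}\|f\|_2,\label{rad2}\\
\langle S[1],L^{-1}S[1]\rangle\ge cp\int\la^{-2}ds .\label{rad3}
\end{gather}
\end{lemma}

\begin{proof}
Let $c_q=\int q\psi$ and $\phi=L_\cX^{-1}S$. Since $|\xi'|\lesssim\ve$, \eqref{diag} gives, in $H^1_0$,
\begin{equation}\label{split}
L^{-1}S=c_q\la^{\alpha-1/2}(\mathcal D^{-1}f)\Psi+\phi+O(\ve^{0.4}\|f\|_2).
\end{equation}
The source $S$ is radial, whereas $\ba\cdot\nabla_yV_\la$ is odd. So \eqref{coer} gives $Q(\phi)\lesssim\|f\|_2^2$, and \eqref{rad1} follows.

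To prove \eqref{rad2}, let $\phi_o$ be the odd part of $\phi$ in the tube. Put $\varsigma=(r_1/r_0)^{1/2}$, and define
$$\eta=1\ \text{ for }r\le r_1,\qquad\eta=\frac{(r_1/r)^{1/2}-\varsigma}{1-\varsigma}\ \text{ for }r_1\le r\le r_0 .$$
Then $|\nabla\eta|^2\le(\eta^2+2\varsigma^2)/(2r^2)$. The functions $\eta\phi_o$ and $\eta^2\phi_o$, extended by zero, belong to $\cX$. In the tube, the coefficients of $Q$ are even up to relative errors $\lesssim\ve^{0.1}$. Testing the equation for $\phi$ with $\eta^2\phi_o$, we find
$$Q(\eta\phi_o)-\int|\nabla\eta|^2\phi_o^2\lesssim\ve^{0.1}\big(\|\nabla\phi\|_2^2+\|f\|_2^2\big).$$
On each circle, the mean of $r^{-2}\phi_o^2$ is at most that of $|\nabla_y\phi_o|^2$. So the integral on the left is absorbed by the first term of \eqref{coer}, up to an error of the same size as the right-hand side. By \eqref{coer2},
$$\|\nabla(\eta\phi_o)\|_2\le\ve^{0.045}\|f\|_2 .$$
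This controls the pairing with the odd part of $\cR$ on $\{r<r_1\}$. The even part of $\cR$ and the region $r>r_1$ are controlled by Lemma \ref{error}(ii). This proves \eqref{rad2}.

Now let $f=1$. The first term of \eqref{split} contributes $O(\int\la^{-2}ds)$ to \eqref{rad3}. The second contributes
$$\sup_{\phi'\in\cX}\ \langle S,\phi'\rangle^2/Q(\phi').$$
Take $\phi'=\la^{-1}Z(y/\la)\eta_1(r)$, where $\eta_1$ goes from $1$ at $r_1$ to $0$ at $r_0$, linearly in $\log r$. By \eqref{qZ}, $\phi'\in\cX$ and $\langle S,\phi'\rangle\ge c\int\la^{-2}ds$. We have $\mathcal LZ=0$, and $|Z|\le C$ on the support. Hence
$$Q(\phi')\le C\iint\la^{-2}|\nabla\eta_1|^2\,dy\,ds+\ve^{0.09}l\le\frac Cp\int\la^{-2}ds .$$
This proves \eqref{rad3}.
\end{proof}

\section{The non-linear problem: proof of Propositions \ref{nonlin} and \ref{res}}\label{nonlinsec}

\begin{proof}[Proof of Proposition \ref{nonlin}]
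The function $w$ has bounded frequencies, so it and its derivatives satisfy
$$\|w\|_\infty\le C\|w\|_4\lesssim\ve^{1/4},\qquad\|w\|_2\lesssim1 .$$
Put $\mathcal N(\phi)=g(v_X+\phi)-g(v_X)-g'(v_X)\phi$. The equation for $\zeta$ is
$$\zeta=L^{-1}\big(-\cR-L(w\Psi)+\mathcal N(w\Psi+\zeta)\big).$$
Now $L(w\Psi)$ equals $\la^{-2}(1-\kappa\cdot y)^{-1}(\mathcal Dw)\Psi$, which annihilates $\cH$, plus a term of $\|\cdot\|_{**}$ norm $\lesssim\ve^{3/4}$. Also $\|\mathcal N(w\Psi)\|_{**}\lesssim\ve^{1/2}$, and the Lipschitz constant of $\zeta\mapsto\mathcal N(w\Psi+\zeta)$ is $\lesssim\ve^{1/4}$.

By Proposition \ref{linprop} and the contraction principle, $\zeta$ exists and $\|\zeta\|_*\lesssim\ve^{0.49}$. Moreover
$$\zeta=-L^{-1}\big(\cR-\tfrac12S[w^2]\big)+O(\ve^{0.72}).$$
The finitely many constraints that define $\cH$ are smooth in $X$, so $\zeta$ is smooth by the implicit function theorem. Taylor's formula gives
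\begin{align*}
\cF={}&E+\langle\cR,w\Psi\rangle+\frac12Q(w\Psi)-\frac16\int g''(v_X)(w\Psi)^3-\frac1{24}\int g'''(v_X)(w\Psi)^4\\
&-\frac12\big\langle\cR-\tfrac12S[w^2],\,L^{-1}\big(\cR-\tfrac12S[w^2]\big)\big\rangle+O(\ve^{1.2}).
\end{align*}
We examine these terms in turn.

\emph{Linear and quadratic terms.} Since $\Psi$ is radial, the odd first order terms of Lemma \ref{error} and of the metric integrate to zero. This gives $|\langle\cR,w\Psi\rangle|\lesssim\int\omega|w|\lesssim\ve^{1.23}$. In $Q(w\Psi)$ we also integrate the term containing $\la'ww'$ by parts, and obtain
$$\frac12Q(w\Psi)=\frac12\int(w_\tau^2-k^2w^2)\,d\tau+O(\ve^{1.4})=\frac k{2\cT}\sum\sigma_n|A_n|^2+O(\ve^{1.4}),$$
where
$$\sigma_n=(\sigma+2\pi n)\Big(1+\frac{\sigma+2\pi n}{2k\cT}\Big).$$

\emph{Cubic and quartic terms.} Replacing $v_X$ by $V_\la$, and the metric by the product metric, costs $\lesssim\ve^{5/4}$. We are left with integrals of $w^3$ and $w^4$ against powers of $\la$. The parts with frequencies near nonzero multiples of $k$ are $\lesssim\ve^{5/4}$, by integration by parts. So the cubic term is negligible, and the quartic term is a bounded multiple of $\cT^{-2}\int\la^{2\alpha-1}|A|^4d\tau$.

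\emph{The term containing $L^{-1}$.} By \eqref{diag} and Lemma \ref{error}(ii),
$$\langle\cR,L^{-1}\cR\rangle=\langle\cR,L^{-1}_\cX\cR\rangle+O(\ve^{1.4}).$$
By \eqref{rad2}, the cross term is $\lesssim\ve^{1.04}$. Write $2\cT w^2=f_0+f_2$, with $f_0=|A|^2$ and $f_2=\operatorname{Re}(A^2e^{2ik_N\tau})$. The profile $q_2=(\mathcal L+4k^2)^{-1}q$ is radial and decays exponentially. The frequencies of $f_2$ lie within $Cb$ of $\pm2k$. Hence $\zeta_2=f_2\la^{\alpha-1}q_2(y/\la)$ satisfies
$$\|L\zeta_2-S[f_2]\|_{**}\lesssim b\|f_2\|_2 ,$$
and it belongs to $\cH$ up to a relative error $\lesssim\ve$. By \eqref{rad1}, for $i=0,2$,
$$\langle S[f_i],L^{-1}S[f_2]\rangle=\langle S[f_i],\zeta_2\rangle+O(p^Cbh^2)\|f_i\|_2\|f_2\|_2 .$$
For $i=0$ the first term on the right is oscillatory, hence negligible. For $i=2$ its non-oscillatory part is a bounded multiple of $\int\la^{2\alpha-1}|A|^4d\tau$.

Collecting terms, we obtain \eqref{expa} with
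$$8k\cT\langle\cM f,f\rangle=\langle S[\tilde f],L^{-1}S[\tilde f]\rangle+c_1\int\la^{2\alpha-1}f^2\,d\tau .$$
Here $|c_1|\le C$, and $\tilde f$ is the projection of $f$ on the modes $|n|\le2N_1$. The largest error in $\mathsf r$ is $\lesssim bh^2=\ve^{0.008}$. The bounds \eqref{twist} follow from \eqref{rad1} and \eqref{rad3}.

It remains to differentiate in $A$. The function $w$ is linear in $A$, and the estimates for the explicit terms hold for their polarized forms. Differentiating the fixed point equation once and twice shows that the $A$-derivatives of $\zeta$ obey the same bounds as $\zeta$. So $\mathsf r$ is estimated in $C^2$ as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{res}]
The model equation is
$$-iA'+\sigma A=(\cM|A|^2)A\qquad\text{on }\R/\Z .$$
It has the solution $A^0=\sqrt{I_0}\,e^{i\beta_0}$, where $I_0=\sigma/\langle\cM1,1\rangle$ and $\beta_0'=I_0\cM1-\sigma$. The function $\beta_0$ is periodic and $\|\beta_0'\|_2\lesssim1$. So we can fix $\iota=p^{-C}$ such that $\beta_0$ varies by at most $1/10$ on $[0,\iota]$. Given $\vartheta$, we choose the additive constant in $\beta_0$ so that $\int_0^\iota A^0$ has argument $\vartheta$.

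Let $P$ be the projection on the modes $|n|\le N_1$. It is bounded on $L^4$. Let $\Sigma$ be the Fourier multiplier $(\sigma_n)$. We look for $A$ near $A^0$ and $\nu\in\R$ such that
\begin{equation}\label{amp}
\Sigma A-P\big[(\cM|A|^2)A\big]+\tfrac12\nabla\mathsf r(A)=\nu P\big[ie^{i\vartheta}1_{[0,\iota]}\big],\qquad\operatorname{Im}\Big(e^{-i\vartheta}\int_0^\iota A\Big)=0 .
\end{equation}

First consider the linearization of the model equation, with right-hand side $A^0f$. In the unknown $A^0(x_1+ix_2)$, it reads
$$-x_1'=\operatorname{Im}f,\qquad x_2'-2I_0\cM x_1=\operatorname{Re}f .$$
The multiplier $\nu$ makes the first equation solvable. By \eqref{twist}, the additive constant in $x_1$ makes the second solvable. The phase condition fixes the constant in $x_2$. So the linearized system, including $\nu$ and the phase condition, has an inverse of norm $\lesssim1$ from $L^1$ to $L^\infty$.

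Now add $iA$ to both sides of the first equation in \eqref{amp} and apply $(\Sigma+i)^{-1}P$. This gives a fixed point problem in $L^4$. The symbols of $(\Sigma+i)^{-1}P$ and $(\sigma-i\partial_z+i)^{-1}$ differ by $O(b)$ in $\ell^2$. By Young's inequality, these operators differ by $O(b)$ as maps from $L^{4/3}$ to $L^4$. Thus our problem is a $C^1$ perturbation of the model one, of size $\lesssim\ve^{0.005}$. It has a locally unique, non-degenerate solution with $\|A-A^0\|_4\lesssim\ve^{0.005}$. This solution is $C^1$ in $(X,\vartheta)$.

Test \eqref{amp} with $A$. By the phase condition, the term with $\nu$ disappears. So the bracket in \eqref{expa} equals
$$\frac12\langle\cM|A|^2,|A|^2\rangle+O(\ve^{0.004})=\frac{\sigma^2}{2\langle\cM1,1\rangle}+O(\ve^{0.004}).$$
This is the expansion of $I$, with $\mathfrak c=k/(4\cT\langle\cM1,1\rangle)$. Differentiating the phase condition in $\vartheta$ shows that $\partial_\vartheta I$ is a nonzero multiple of $\nu$. This gives the last assertion.
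\end{proof}

\section{The minimization}\label{min}

We first show that the boundary of $\cB$ is higher than the infimum, by a margin which exceeds $E-F$.

\begin{proposition}\label{depth}
The constants $c_0,C_*,B,\delta$ can be chosen so that the following holds for large $p$. If $0\le\rho\lesssim\ve$ and $\cE=E-\rho\Phi+\Pi$, then
$$\min_{\partial\cB}\cE\ge\min_\cB\cE+c\,p\,\ve h^2 .$$
\end{proposition}

\begin{proof}
We return to the original scale. Let $s$ now be arclength on $\Gamma$, and let $Y=\sum\dot X_j\varphi_j$. By \eqref{Edot},
\begin{equation}\label{macro}
\ve(\dot E-\rho\dot\Phi)=-2\pi m\int\Big(\frac m2\cS\Gamma+\mathbf B\Big)^\perp\cdot Y\,ds+O(\log p)\|Y\|_2 ,
\end{equation}
where
$$\cS\Gamma(s)=\int_{\ve<|u|<\ve l/2}\frac{\Gamma(s+u)-\Gamma(s)}{|u|^3}\,du,\qquad\mathbf B=\frac\bb\ve .$$
In this proof, constants $c,C$ depend only on $\Omega$, except in terms of order $o(p)$ or where a subscript shows otherwise. Given $X\in\partial\cB$, we must lower $\ve\cE$ by a constant times $pK^{-2}$ without leaving $\cB$. There are three cases.

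\medskip
\emph{Case 1: $\|DX\|^2\ge L_0^2+\delta/2$.} By Lemma \ref{energy},
\begin{equation}\label{lead}
\ve\cE/p=4\pi\bar\ell+C_*\|\ell-\bar\ell\|^2+o(1).
\end{equation}
Moreover $\bar\ell\ge L_0-o(1)$ and $\|DX\|^2=\bar\ell^2+\|\ell-\bar\ell\|^2$. So $\ve\cE(X)\ge\ve\cE(X^0)+c\delta p$.

\medskip
\emph{Case 2: $\|\Delta X\|\ge3B/4$.} We follow the flow
$$\dot X=\Delta X+C_0\bn(X)$$
as long as $\|\Delta X\|\ge B/2$. This lasts for a time at least $cK^{-2}$.

We check that the flow stays in $\cB$. At a vertex which minimizes $d$, we have $\bn\cdot\Delta X_j\ge-C$. So the obstacle constraint is preserved if $C_0=C_0(\Omega)$ is large. Next,
\begin{align*}
\tfrac d{dt}\|DX\|^2&\le-2\|\Delta X\|^2+C\|\Delta X\|,\\
\tfrac d{dt}\|\Delta X\|^2&\le-2\|D\Delta X\|^2+C\|\Delta X\|(\|\Delta X\|+1).
\end{align*}
Since $\|\Delta X\|^2\le\|DX\|\,\|D\Delta X\|$, both derivatives are negative for large $B$.

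Let $\cS_t\Gamma$ be defined like $\cS\Gamma$, but with increments of the parameter $t\in\R/\Z$. An increment $u$ of $t$ corresponds to the arclength $|\Gamma'|u(1+O(|u|^{1/2}))$. The normal part of the increment of $\Gamma$ is at most $Cu^2$ times the maximal function of $\Gamma''$. Therefore, in $L^2$,
$$(\cS\Gamma)^\perp=|\Gamma'|^{-2}(\cS_t\Gamma)^\perp+O_B(1).$$
Now $\cS_t\Gamma$ is obtained from $\Gamma''$ by the Fourier multiplier
$$\int_{\ve<|u|<1/2}\frac{1-\cos\varkappa u}{\varkappa^2|u|^3}\,du .$$
It takes values in $[0,Cp]$, and it is at least $c\log h\ge cp$ for $|\varkappa|\le\pi K$. Put $Y_1=\sum\Delta X_j\varphi_j$. As in \eqref{riesz},
$$\int\cS_t\Gamma\cdot Y_1\,dt\ge cp\|\Delta X\|^2 .$$
The tangential part of $Y_1$ has norm at most $C\|D\ell\|+o(1)$. Also $|\mathbf B|\le Cp/c_0$ by \eqref{fb}, and $|\Gamma'|=L_0+o_\delta(1)$. Finally, $\dot\ell_j=u_j\cdot D\dot X_j$, and a summation by parts gives
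$$\ve\dot\Pi\le-2C_*p\|D\ell\|^2+o_\delta(1)p .$$
Altogether,
$$\frac{\ve\dot\cE}p\le-c\|\Delta X\|^2+C\|\Delta X\|\,\|D\ell\|-2C_*\|D\ell\|^2+\frac C{c_0}(\|\Delta X\|+1)+o_\delta(1).$$
Given $c_0$, we choose $C_*$ large, then $B$ large, and then $\delta$ small. The right-hand side is then at most $-1$, as required.

\medskip
\emph{Case 3: neither of the above.} Then $\min d(X_j)=d_0$. Let $\beta=(2-d/d_0)_+$. We follow the flow \eqref{corr} with $n_j=\beta(X_j)\bn(X_j)$ for a time $K^{-3/2}$. It leaves $\Pi$ constant.

We have $\|D\dot X\|\lesssim1$ and $\|\Delta\dot X\|\lesssim K$, so the first two constraints of $\cB$ are not reached. At a vertex which minimizes $d$, we have $|T_j\cdot\bn|\lesssim K^{-1/2}$, so $d$ increases there. Hence the flow stays in $\cB$. Also $Y^\perp=(\beta\bn)^\perp+O(K^{-1/3})$.

The function $d\circ\Gamma$ is positive and bounded in $C^{1,1/2}$. So $|(d\circ\Gamma)'|\le C_Bd_0^{1/3}$ on the support of $\beta$. Likewise $\int\beta\,ds\ge c_Bd_0^{2/3}$, and hence
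$$\|\beta\|_2\le C_{B,c_0}\,p^{1/3}\int\beta\,ds .$$

Blow up at a point of the support of $\beta$, at the scale $d$. The domain becomes a half-space, and $\Gamma$ becomes a line parallel to its boundary. By \eqref{H}, the points at distance greater than $Rd$ contribute $O(1/R)$ to $d\,\mathbf B$. The method of images gives, uniformly,
$$d\;\mathbf B^\perp\cdot\bn\longrightarrow2\int_\R\frac{2\,du}{(4+u^2)^{3/2}}=2 .$$
So $\mathbf B^\perp\cdot\bn\ge1/(2d_0)$ on the support of $\beta$.

Next, $(\Gamma(s+u)-\Gamma(s))\cdot\bn=d(\Gamma(s+u))-d(\Gamma(s))+O(u^2)$. Since $\beta$ is a decreasing function of $d$, symmetrizing the double integral gives
$$\int\cS\Gamma\cdot\bn\,\beta\,ds\ge-Cp\int\beta\,ds .$$
By \eqref{fb}, the tangential part of $\cS\Gamma$ is $O_B(1)$ in $L^2$. So \eqref{macro} yields
$$\ve\dot\cE\le-2\pi m\,p\Big(\frac1{2c_0}-C-o(1)\Big)\int\beta\,ds .$$
We fix $c_0$ small, depending only on $\Omega$. Then $\ve\dot\cE\le-1$, and $\ve\cE$ decreases by at least $K^{-3/2}\gg pK^{-2}$.
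\end{proof}

\begin{proof}[Proof of Theorem \ref{teo}]
Take $C_1$ from Proposition \ref{res}, and put
$$C_2=2C_1+1,\qquad\rho=200\,\ve p^{C_1},\qquad G=F-\rho\Phi+\Pi,\qquad G_*=\inf_\cB G .$$
By Propositions \ref{depth} and \ref{linprop}(a),
\begin{equation}\label{gap}
G\ge G_*+c\,p\,\ve h^2\qquad\text{on }\partial\cB .
\end{equation}
Choose $X_*\in\cB$ with $G(X_*)\le G_*+\rho/10$. Then choose $N$ so that $4\le\sigma(X_*)\le11$. On the compact set $\cB_N\times S^1$, Proposition \ref{res} gives
$$\tilde I:=I+\Pi-2\pi N\rho=G-\rho\sigma+\mathfrak c\,\sigma^2+O(\ve^{1.001}).$$
At $X_*$ we have $\tilde I\le G_*-3\rho$. The boundary of $\cB_N$ has three parts.
\begin{itemize}
\item If $\sigma=1$, then $\tilde I\ge G_*-2\rho$.
\item If $\sigma=p^{C_2}$, then $\mathfrak c\,\sigma^2\ge2\rho\sigma$, so $\tilde I\ge G_*$.
\item If $X\in\partial\cB$, then $\tilde I\ge G_*$ by \eqref{gap}, because $\rho\sigma\lesssim\ve$.
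\end{itemize}
So $I+\Pi$ attains its minimum at an interior point $(X,\vartheta)$. By Lemma \ref{crit}, $v=v_X+w\Psi+\zeta$ solves \eqref{eqex}. It is nontrivial, so it gives a solution $u_p$ of \eqref{P}.

At the minimum, $G(X)-G_*\lesssim\ve$. Comparing with $X^0$ in \eqref{lead}, we get $\|DX\|\to L_0$. So, up to subsequences, $\Gamma$ converges in $C^1$ to a shortest non-contractible loop. By \eqref{eps}, $(p\ve^2)^{-1/(p-1)}\to\sqrt e$. Moreover $\|v-v_X\|_\infty\to0$, $\max v_X=p(1+o(1))$, and $g(v)$ has mass $8\pi+o(1)$ per unit length of $\gamma$. The limits stated in the theorem follow.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{spec}]
Consider the eigenvalue problem $-\Delta\phi=\nu g'(V)\phi$ on $\R^2$, for functions with finite Dirichlet integral. By stereographic projection, and since $g'(V)\le C\jy^{-3.99}$, its spectrum converges to that of $-\Delta_{S^2}\phi=2\nu\phi$. The latter is $0,1,1,1,3,\dots$, and the eigenfunctions converge uniformly. Two of the eigenvalues near $1$ equal $1$ exactly, with eigenfunctions $\partial_iV$.

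The third has a radial eigenfunction $\phi$ which converges to $\phi_0=(8-|y|^2)/(8+|y|^2)$. We have $Z\to2\phi_0$ locally, and $|y|Z'\to-\alpha m$ at infinity. Green's formula gives
$$(\nu-1)\int g'(V)\phi Z=-2\pi\alpha m\,\phi(\infty).$$
Since $\phi(\infty)\to-1$, we get $\nu\ge1+c/p$.

It follows that $\mathcal L$ has exactly one negative eigenvalue, and it converges to the negative eigenvalue of $-\Delta-e^W$. The first identity in \eqref{qZ} follows from $\mathcal LZ=0$. The second follows by differentiating at $\la=1$ the eigenvalue $-k^2/\la^2$ of $-\Delta-g'(V_\la)$.

The quadratic form on $B_R$ splits into a radial part and a part with zero mean on circles. Let $Q_2$ be the form of $\mathcal L$ on $\R^2$.

If $\phi$ is radial, extend it by a constant outside $B_R$; this can only decrease the form. Choose $t$ so that $\int g'(V)(\phi+t\psi)=0$. Then
$$Q_2(\phi)=Q_2(\phi+t\psi)+k^2t^2\ge\frac cp\|\nabla(\phi+t\psi)\|_2^2+k^2t^2 .$$
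The right-hand side controls $\|\nabla\phi\|_2$ and the local $L^2$ norm of $\phi$. So it controls $\|\jy^{-1}\phi\|_{L^2(B_R)}$, up to powers of $p$ and $\log R$.

Now let $\phi$ have zero mean on circles. On such functions the form of $-\Delta-e^W$ is nonnegative, and its kernel is spanned by the $\partial_iW$. Since $\int\phi^\perp\mathbf Z=0$, a compactness argument shows that the form of $\mathcal L$ on $B_R$, evaluated at $\phi^\perp$, is at least $c\|\nabla\phi^\perp\|_2^2$ for large $p$ and $R$. Because $\mathcal L\nabla V=0$, the terms containing $\ba\cdot\nabla V$ reduce to integrals over $\partial B_R$. They are bounded by
$$CR^{-1}|\ba|\,\|\nabla\phi^\perp\|_2+CR^{-2}|\ba|^2 .$$
Finally, $\||y|^{-1}\phi^\perp\|_2\le\|\nabla\phi^\perp\|_2$ for such functions. This completes the proof.
\end{proof}

\end{document}
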